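\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dL}{d_{\mathsf L}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Map}{\mathscr{M}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\bth}{\boldsymbol{\theta}}

\title{Uniqueness of L\'evy Maps and of Scaling Limits\\ of Planar Maps with Prescribed Degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Does a labelled L\'evy excursion determine its L\'evy map? Kortchemski and Marzouk defined these spaces as subsequential limits of random planar maps and computed their fractal dimensions. We prove that the limit is unique and explicit, with or without a Gaussian component. More generally, we identify all the scaling limits of uniform bipartite planar maps with arbitrary prescribed face degrees. We also strengthen the dimension formulae into an estimate for the volume of all small balls. The proof does not use the known uniqueness theorems for the Brownian sphere and the stable maps, and it recovers them.
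\end{abstract}

{\small\tableofcontents}

\section{Introduction}

The purpose of this paper is to show that L\'evy maps do not depend on the subsequence that defines them, and to give a formula for their metric. Our estimates concern finite maps and are uniform in the face degrees, so they apply well beyond the L\'evy setting.

\subsection{Motivation and literature}

\paragraph*{The Brownian sphere and stable maps.}
Bipartite planar maps are coded by labelled trees~\cite{BDG04}, and the convergence of the labels implies the tightness of the rescaled maps~\cite{LG07}. Identifying the limit is much harder, because the labels only record the distances to one point. This was achieved by Le~Gall~\cite{LG13} and Miermont~\cite{Mie13} for the Brownian sphere, and then by Bettinelli \&~Miermont~\cite{BM17,BM22} for Brownian surfaces with boundaries. Curien, Miermont \&~Riera~\cite{CMR25} solved the case of the stable maps of~\cite{LGM11}, in which large faces appear at every scale.

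\paragraph*{L\'evy maps.}
Kortchemski \&~Marzouk~\cite{KM25} replaced the stable process by a general L\'evy process with no negative jump. They call any subsequential limit of the corresponding maps a \emph{L\'evy map}, and their main result on these spaces expresses the fractal dimensions in terms of the Blumenthal--Getoor exponents. Uniqueness is the first of their open questions. They point to two obstacles: self-similarity is lost, and the method of~\cite{CMR25} is not expected to handle a Gaussian component.

\paragraph*{Prescribed degrees.}
Conditioning any of these models on its face degrees gives a uniform map with these degrees. Marzouk~\cite{Mar22} proved that such maps are always tight after rescaling, and that they converge to the Brownian sphere, disk, or tree when no inner face is macroscopic. For general large faces he proved the convergence of the labels~\cite{Mar24}, and Blanc-Renaudie~\cite{BR22} studied the limiting labelled looptrees by other methods. Both leave the convergence of the maps open. To our knowledge it has only been established in the Brownian and stable regimes above.

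\subsection{Main results}

\subsubsection*{The limit spaces}

An excursion $X$ on $[0,1]$ with no negative jump codes a looptree, through a pseudo-distance $d_{\mathscr L}$, and this looptree carries a Gaussian label process $Z$. The definitions are recalled in Section~\ref{ssec:continuum}. For $s\le t$, put
\[D^\circ(s,t)=D^\circ(t,s)=Z_s+Z_t-2\max\Bigl(\min_{[s,t]}Z,\min_{[0,s]\cup[t,1]}Z\Bigr),\]
and define
\begin{equation}\label{eq:Dstar}
D^*(s,t)=\inf\sum_{j=1}^K D^\circ(s_j,t_j),
\end{equation}
where the infimum runs over all finite sequences such that the pairs $(s,s_1)$, $(t_j,s_{j+1})$, and $(t_K,t)$ are at $d_{\mathscr L}$-distance $0$. We let $\Map(X)$ be the quotient $[0,1]/\{D^*=0\}$, equipped with $D^*$ and with the image $\Vol$ of the Lebesgue measure. Maps are equipped with the graph distance and the uniform probability on their vertices.

\subsubsection*{Uniqueness}

As in~\cite{KM25}, consider a L\'evy process with no negative jump, infinite variation paths, and integrable characteristic function at every positive time. Let $\psi$ be its Laplace exponent and $X^{\mathrm{ex}}$ its excursion with unit duration.

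\begin{thm}\label{thm:Levy}
Let $M^n$ be a random rooted and pointed bipartite map with $n$ edges, uniformly distributed given its face degrees. Suppose that its {\L}ukasiewicz path satisfies $a_n^{-1}W^n_{\lfloor n\cdot\rfloor}\to X^{\mathrm{ex}}$ in distribution for the Skorokhod topology, where $a_n\to\infty$. Then
\[(2a_n)^{-1/2}M^n\longrightarrow\Map(X^{\mathrm{ex}})\]
in distribution for the Gromov--Hausdorff--Prokhorov topology. Moreover every subsequential limit $D$ of the distances, taken jointly with the coding processes, equals $D^*$ almost surely.
\end{thm}

This applies for instance to the biconditioned maps of~\cite[Section~3]{KM25}, which are coded by stable processes with a drift. We deduce it from a more general statement. Let $\bth=(\theta_i)_{i\ge1}$ be nonnegative and nonincreasing, with $\theta_0^2:=1-\sum_{i\ge1}\theta_i^2\ge0$. Let $X^{\bth}$ be the excursion obtained by cyclically shifting at its infimum the bridge
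\[\theta_0B_t+\sum_{i\ge1}\theta_i(\mathbf 1_{\{U_i\le t\}}-t),\qquad t\in[0,1],\]
where the Brownian bridge $B$ and the uniform variables $U_i$ are independent.

\begin{thm}\label{thm:degrees}
Let $M^n$ be a uniform rooted bipartite map with $n$ edges and face degrees $2k_{n,1}\ge2k_{n,2}\ge\dotsb$. Suppose that
\begin{equation}\label{eq:hyp}
\sigma_n^2:=\sum_ik_{n,i}(k_{n,i}-1)\to\infty
\qquad\text{and}\qquad
k_{n,i}/\sigma_n\to\theta_i\quad\text{for every }i\ge1.
\end{equation}
Then $(2\sigma_n)^{-1/2}M^n\to\Map(X^{\bth})$ in distribution for the Gromov--Hausdorff--Prokhorov topology. Moreover every subsequential limit $D$ of the distances, taken jointly with the coding processes, equals $D^*$ almost surely.
\end{thm}

There is no restriction on $\bth$. The condition $\sigma_n\to\infty$ only says that the number of vertices diverges, and the second condition in~\eqref{eq:hyp} always holds along a subsequence. The spaces $\Map(X^{\bth})$ are therefore all the possible limits. A diagonal argument shows in addition that their law is continuous for the pointwise convergence of $(\theta_i)_{i\ge1}$.

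\subsubsection*{Volume of balls and fractal dimensions}

Put $\psi_{\bth}(\lambda)=\theta_0^2\lambda^2+\sum_{i\ge1}\min(\lambda\theta_i,\lambda^2\theta_i^2)$.

\begin{thm}\label{thm:volume}
Let $(\Map,\Psi)$ be either $(\Map(X^{\mathrm{ex}}),\psi)$ or $(\Map(X^{\bth}),\psi_{\bth})$. Almost surely, for every $\eta>0$ and every $r>0$ small enough,
\[\frac{r^{\eta}}{\Psi(r^{-2})}\le\Vol(B(x,r))\le\frac{r^{-\eta}}{\Psi(r^{-2})}\qquad\text{for all }x\in\Map.\]
Consequently the Hausdorff and lower Minkowski dimensions equal $2\liminf_{\lambda\to\infty}\log\Psi(\lambda)/\log\lambda$, and the packing and upper Minkowski dimensions equal twice the corresponding upper limit.
\end{thm}

In the L\'evy case the dimensions are those of~\cite[Theorem~1.2]{KM25}, where the upper bound on the volume is proved at a typical point only.

\subsubsection*{Main techniques and difference with previous work}

The general plan is that of~\cite{LG13,Mie13,CMR25}: a geodesic $\gamma$ between two random vertices $x_1,x_2$ must be approximated by finitely many pieces of geodesics directed towards a third one $x_0$. We study it through the coordinates
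\[\phi_1=d(x_1,\cdot)-d(x_0,\cdot)\qquad\text{and}\qquad\phi_2=d(x_2,\cdot)-d(x_0,\cdot).\]
The plane in which $(\phi_1,\phi_2)$ takes its values is also the space of delays in the bijection with three sources of~\cite{Mie09,BFG14}. We show that a piece of $\gamma$ that cannot be approximated produces a whole square of delays for which a triple point of the three cells lies near $\gamma$. It then suffices to show that the rescaled area of the delays with a triple point within distance $r$ of $\gamma$ is at most $r^{1+c}$.

The exponent $1$ comes from the Sparre Andersen theorem, which holds for every symmetric walk. The gain $c$ has two possible origins. If small faces carry little of the variance $\sigma^2$, then a triple point is unlikely to sit in one of them. Otherwise a positive proportion of scales are regular, and each of them offers a chance of a shortcut of $\gamma$. No exact calculation or scaling is involved, and no prior knowledge of the topology is needed.

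Several ideas are borrowed. Counting bad points through labelled maps with several faces, with a gain at every scale, follows~\cite{Mie13}. Comparing geodesics through the minimum of the labels on the interface between two cells comes from~\cite{Mie09}. Uniform volume bounds were obtained by re-rooting in~\cite{LG10}, and we use the line-breaking construction of trees with given degrees, see~\cite{ADMM,BR22}.

\subsection{Open questions and plan}

We only consider bipartite maps on the sphere. We do not determine the topology of $\Map(X^{\bth})$, nor exact gauge functions for its volume.

Section~\ref{sec:setting} recalls the coding and states the key discrete result, Theorem~\ref{thm:discrete}. Section~\ref{sec:labels} gathers estimates on labels, and Section~\ref{sec:volume} bounds the volume of balls. Section~\ref{sec:sources} deals with two and three sources. We prove Theorem~\ref{thm:discrete} in Section~\ref{sec:surgery} and the three theorems above in Section~\ref{sec:limit}.

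\section{Planar maps and labelled looptrees}\label{sec:setting}

\subsection{The discrete setting}

Fix finitely many positive integers $k_i$ and put
\[n=\sum_ik_i,\qquad m=\sum_i(k_i-1),\qquad\sigma^2=\sum_ik_i(k_i-1).\]
Let $M$ be a uniform rooted bipartite map with numbered faces, the $i$'th having degree $2k_i$. It has $m+2$ vertices. Let $d$ be its graph distance, let $x_0,x_1,x_2$ be independent uniform vertices, and write $f_i=d(x_i,\cdot)$ and $d_{12}=d(x_1,x_2)$.

\subsubsection*{Looptrees and labels}

We use the bijection of~\cite{BDG04} in the form of~\cite[Section~2]{Mar24}. It codes $(M,x_0)$ by a uniform rooted looptree with loops of lengths $k_i$, equipped with a uniform good labelling. This means that along each loop the label increments are at least $-1$, and that these \emph{bridges} are uniform and independent. The vertices of the looptree are those of $M$ other than $x_0$, and the labels equal $f_0$ up to a shift. The contour of the looptree visits $n$ corners, with labels $Z_0,\dots,Z_{n-1}$, and the law of the labelled looptree is invariant under shifts of the root along the contour. The edges of $M$ link each corner to its \emph{successor}, which is the next corner in the cyclic order with a smaller label, or $x_0$ if there is none.

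A looptree is equivalent to a plane tree whose internal nodes are the loops. The $i$'th loop has $k_i$ \emph{slots}, one at the end of each of its edges, and there is an extra root slot. Each slot is filled with a loop or a leaf, and the leaves correspond to the vertices. The {\L}ukasiewicz path $W$ has increments $k_i-1$ for loops and $-1$ for leaves, in depth-first order. The looptree distance satisfies $\dL(i,i+1)\le1$ and
\begin{equation}\label{eq:dW}
\dL(i,j)\le W_i+W_j-2\min_{[i,j]}W.
\end{equation}
Starting from $\mu$ root slots gives \emph{forests}. By the cycle lemma, there are $\mu(n'-1)!/l!$ forests made of given numbered loops, where $n'$ is the number of nodes and $l$ the number of leaves. The \emph{depth} of a family of labelled trees is the largest absolute difference between a label and that of the root of its tree.

\subsubsection*{The tree of successors}

Let $\T_0$ be the tree rooted at $x_0$, whose other nodes are the corners, and in which the parent of a corner is its successor. Define $\T_1$ and $\T_2$ in the same way from $x_1$ and $x_2$. The branches of $\T_i$ project to geodesics of $M$ towards $x_i$. For two corners, with cyclic intervals on the right,
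\begin{equation}\label{eq:cactus}
0\le d_{\T_0}(i,j)-\Bigl(Z_i+Z_j-2\max\bigl(\min_{[i,j]}Z,\min_{[j,i]}Z\bigr)\Bigr)\le2.
\end{equation}
For two vertices, let $d^\circ(u,v)$ be the smallest distance in $\T_0$ between a node at $u$ and a node at $v$. Then $d\le d^\circ$, with equality for neighbours and along branches. Finally let
\[d^K(u,v)=\min\Bigl\{\sum_{j=1}^Kd^\circ(v_{j-1},v_j)\colon v_0=u,\ v_K=v\Bigr\}.\]

\begin{thm}\label{thm:discrete}
For every $\delta>0$ there exist $K$ and $\sigma_0$ such that, for every sequence $(k_i)$ with $\sigma\ge\sigma_0$,
\[\P\bigl(d^K(x_1,x_2)\le d(x_1,x_2)+\delta\sqrt\sigma\bigr)\ge1-\delta.\]
\end{thm}

\subsubsection*{Conventions}

Erasing the loops of length $1$ changes none of $m$, $\sigma$, $d$, $d^\circ$, $\dL$. It also preserves uniformity, since the number of ways to insert them back only depends on the number of edges. \emph{In Sections~\ref{sec:labels} to~\ref{sec:surgery} we therefore assume that $k_i\ge2$ for all $i$.} Then $n\le2m$, $k_i\le2\sigma$, and $H:=m/\sigma\ge1/2$.

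Let $\Delta$ be the length of a random loop, the $i$'th being chosen with probability $(k_i-1)/m$. For $\rho\ge1$ put
\[w(\rho)=\E[\min(\Delta,\rho)]\qquad\text{and}\qquad T(\rho)=\rho^2/w(\rho).\]
The function $w$ is concave and nondecreasing, with $1\le w(\rho)\le\rho$ and $w(\infty)=\sigma^2/m$. Hence, for $y\ge1$,
\begin{equation}\label{eq:T}
yT(\rho)\le T(y\rho)\le y^2T(\rho),\qquad\text{and}\qquad\frac{\rho^2}{\sigma^2}\le\frac{T(\rho)}m\le\frac{2\rho}{\sigma}\quad\text{if }\rho\le2\sigma.
\end{equation}

Our estimates involve a parameter $r$. They are claimed \emph{for $r$ small enough and then $\sigma$ large enough in terms of $r$, uniformly in $(k_i)$}. An event has \emph{overwhelming probability} if, for each fixed $q$, its probability is at least $1-r^q$ in this regime. The constants $c,C>0$ and those in $O(\cdot)$ depend neither on $r$ nor on $(k_i)$. We omit integer parts of quantities that tend to infinity.

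\subsection{Continuum looptrees and invariance principles}\label{ssec:continuum}

We recall the construction of~\cite{Mar24}, see also~\cite[Section~2.2]{KM25}. Given an excursion $X$, put $R^t_u=(\inf_{[u,t]}X-X_{u-})^+$ for $u<t$ and $R^t_u=0$ otherwise. Let $C_t$ be the Lebesgue measure of $\{\inf_{[u,t]}X\colon u\le t\}$, and let $d_C(s,t)=C_s+C_t-2\min_{[s,t]}C$. For a jump time $u$, let $\delta_u$ be the distance on the circle of length $\Delta X_u$. Then
\[d^a_{\mathscr L}(s,t)=a\,d_C(s,t)+\sum_u\delta_u(R^s_u,R^t_u),\qquad
Z_t=\frac{Z^C_t}{\sqrt3}+\sum_u\sqrt{\Delta X_u}\;b_u\Bigl(\frac{R^t_u}{\Delta X_u}\Bigr).\]
Here $Z^C$ is centred Gaussian with covariance $\min_{[s,t]}C$, and the $b_u$ are independent Brownian bridges. The zero set of $d^a_{\mathscr L}$ does not depend on $a>0$, and we put $d_{\mathscr L}=d^1_{\mathscr L}$.

We shall use the following result of Marzouk~\cite[Theorems~7.4 and~7.9]{Mar24}. Under~\eqref{eq:hyp}, every subsequence has a further subsequence along which, for some $a>0$ and with the contour time rescaled to $[0,1]$,
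\begin{equation}\label{eq:Marzouk}
\bigl(\sigma_n^{-1}W^n,\ (2\sigma_n)^{-1/2}Z^n,\ \sigma_n^{-1}\dL^n\bigr)\longrightarrow\bigl(X^{\bth},Z,d^a_{\mathscr L}\bigr)
\end{equation}
in distribution. The first convergence holds in the Skorokhod topology and the other two in the uniform topology. The extraction only serves to fix $a$, which depends on the parity of the $k_{n,i}$.

\section{Estimates on the labels}\label{sec:labels}

A bridge $b$ of length $k$ is a random walk with step distribution $(2^{-j-2})_{j\ge-1}$, conditioned on $b_k=0$. We use the following standard facts. The increments are exchangeable. The variable $b_a$ is centred, has a log-concave law, and has variance $2a(k-a)/(k+1)$. Finally $\|\max_{j\le a}|b_j|\|_q\le C_q\sqrt a$ for every $q\ge1$. By independence of the loops, given the looptree,
\begin{equation}\label{eq:moments}
\E[|Z_u-Z_v|^q]\le C_q\,\dL(u,v)^{q/2}.
\end{equation}
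Also the labels have the covariance of the Gaussian free field in which the edges of a loop of length $k$ have resistance $2k/(k+1)\in[1,2]$.

\begin{lem}\label{lem:osc}
Let $\rho\ge1$ and let $I$ be an interval of the contour with at most $\min(T(\rho),n)$ edges. The $\dL$-diameter of $I$ has $L^q$-norm at most $C_q\rho$, and the oscillation of $Z$ on $I$ has $L^q$-norm at most $C_q\sqrt\rho$. For $\rho=2\sigma$ this applies to the whole contour.
\end{lem}

\begin{proof}
After cutting $I$ in three we may assume that it has $j\le n/2$ edges. By re-rooting, we may choose its starting point uniformly in $\{0,\dots,n-j\}$. A uniform cyclic shift turns the increments of $W$ into a uniform permutation. Up to a factor $2$ in expectations, the increments on $I$ are thus $j$ draws without replacement.

Let $J$ count the draws of loops longer than $\rho$, and let $S$ be the walk in which these draws are replaced by $0$. By~\eqref{eq:dW} the diameter is at most $(J+1)(1+4\max|S|)$. From $j\le\rho^2/w(\rho)$ we get $\E[J]\le2$ and $|\E[S_j]|\le1+\rho$. The steps of $S$ are bounded by $\rho$ and their second moments sum to at most $2\rho^2$. The moments of $J$ and $S_j$ are at most those for draws with replacement~\cite[Theorem~4]{Hoe63}, and $(S_i-\E[S_i])/(n+1-i)$ is a martingale. The inequalities of Rosenthal and Doob now give the first bound.

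By~\eqref{eq:moments}, increments of $Z$ over times at most $T(\rho)$ have $L^q$-norm at most $C_q\sqrt\rho$. Since $2^{-i}T(\rho)\le T(2^{-i/2}\rho)$, dyadic chaining bounds the norm of the oscillation by $C_q\sum_i2^{i/q}2^{-i/4}\sqrt\rho$. This converges for $q>4$.
\end{proof}

\begin{lem}\label{lem:forest}
In a uniform labelled forest with $\mu$ roots and arbitrary prescribed loops, the depth of $j$ given trees exceeds $y\sqrt j$ with probability at most $Cy^{-1/2}+j/\mu$.
\end{lem}

\begin{proof}
We may consider the first $j<\mu$ trees, and $y\ge1$. They are coded by the {\L}ukasiewicz path stopped when it hits $-j$. By the cycle lemma, each such stopped path has probability at least $1-j/\mu$ times its probability under a uniform permutation of the increments. Under the latter law, $j$ plus the stopped path is a nonnegative supermartingale. Burkholder's weak-type inequality~\cite[Theorem~3.1]{Bur73} and the Doob decomposition show that its square function exceeds $\lambda$ with probability at most $Cj/\lambda$. So the sum of $k_i(k_i-1)$ over the loops of these trees is at most $(yj)^2$, outside an event of probability $C/y+j/\mu$.

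Condition on this set of loops, and if $j\ge2$ graft the trees on a new loop of length $j$. This gives a uniform looptree, up to the choice of the root. By Lemma~\ref{lem:osc} the expected depth is at most $C\sqrt{yj}$, and we conclude by Markov's inequality.
\end{proof}

\begin{lem}\label{lem:clt}
Fix $N$, $\lambda$, and $\delta>0$, and let $\sigma$ be large enough. Take any looptree made of some of our loops, and $N$ vertices at mutual distances at most $\lambda\sigma$. Their label differences can be coupled with a centred Gaussian vector with the same covariance, with error at most $\delta\sqrt\sigma$ outside an event of probability $\delta$.
\end{lem}

\begin{proof}
At most $2/\varepsilon^2$ loops are longer than $\varepsilon\sigma$, and Donsker's theorem for bridges applies to each of them. The other loops contribute independent centred vectors whose fourth moments sum to at most $C_N\varepsilon\lambda\sigma^2$. Lyapunov's theorem applies to their sum as $\varepsilon\to0$.
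\end{proof}

We also record an elementary bound. If $G$ is Gaussian with standard deviation at least $\kappa$, then for all $b\in\mathbb R$, $0<h\le\kappa$, and $L\ge1$,
\begin{equation}\label{eq:hazard}
\P(|G-b|\le h)\le\frac{CLh}{\kappa}\,\P(G\le b+h)+\e^{-L^2}.
\end{equation}
Indeed, the logarithm of the standard normal distribution function has derivative at most $CL$ on $[-4L,\infty)$.

\section{A line-breaking construction and some volume bounds}\label{sec:volume}

The main result of this section is the following.

\begin{prop}\label{prop:cover}
Fix $\eta>0$ and put $s=r\sqrt\sigma$ and $A=r^{-\eta}$. The following holds with overwhelming probability.
\begin{enumerate}
\item Every ball of radius $s$ in $M$ has between $T(s^2)/A$ and $A\,T(s^2)$ vertices.
\item The contour can be cut into intervals of diameter at most $s/10$ in $\T_0$, such that every ball of radius $s$ in $M$, and every ball of radius $s^2$ in the looptree, meets at most $A$ of them.
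\end{enumerate}
\end{prop}

In the second item we add $x_0$ to an interval that contains a corner with minimal label. Throughout the section $L=r^{-\varepsilon}$, where $\varepsilon=\min(\eta/25,1/8)$. We put $\rho=L^6s^2$ and we \emph{mark} $N=\lceil c_0m/T(L^2\rho)\rceil$ distinct uniform vertices of the looptree, where $c_0$ is a small constant. By~\eqref{eq:T} we have $c/r\le N\le r^{-4}$. Let $\mathcal E$ be the union of the loops used by the simple paths between marks.

\begin{lem}\label{lem:marks}
With overwhelming probability, for each mark $u$, the looptree ball of radius $\rho$ around $u$ contains at most $L$ marks and meets at most $L^2\rho$ edges of $\mathcal E$.
\end{lem}

\begin{proof}
Re-root the looptree at a uniform corner of a given mark. Since $n\le2(m+1)$, the resulting law is at most twice the uniform law. We may thus assume that $u$ is the root vertex.

We use the Foata--Fuchs construction~\cite{ADMM}, in a version for plane trees. Give each of the $n$ slots of the loops an independent uniform time in $[0,1]$. Initially the root slot is \emph{current}. At the time of a slot of loop $i$, we fill the current slot with loop $i$ if this loop is new, and with a leaf otherwise. In both cases the slot just read becomes current. At the end we add a last leaf. This is a bijection between the $n!$ orders of the slots and the looptrees with an order on their leaves. The marks other than $u$ may therefore be taken among the first $N$ leaves.

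Put $p=1/(L^2\rho)$. The number of leaves at time $p$ is $\sum_i(B_i-1)^+$, where the $B_i$ are independent and binomial with parameters $(k_i,p)$. Distinguishing the cases $k_ip\le1$ and $k_ip>1$ gives
\[\E[\e^{-(B_i-1)^+}]\le\exp\bigl(-c\,p^2(k_i-1)\min(k_i,1/p)\bigr).\]
The product over $i$ equals $\exp(-cm/T(1/p))$. If $c_0$ is small enough, then $N$ leaves have been placed by time $p$ with overwhelming probability.

Call \emph{branch} the sequence of loops placed between two consecutive leaves. Only the branches that start in the ball can meet it. Consider the loops of such a branch that are attached inside the ball. A loop of length $k$ brings at most $3\rho y$ edges or slots to the ball, where $y=\min(k/\rho,1)$. Given the past and the identity of this loop, the branch leaves it through a uniform slot. With probability at least $1/3$ the loop is then \emph{balanced}, meaning that the distance to the root increases by at least $k/4$. Consequently $\exp(\sum y/6-\sum_{\text{balanced}}y)$ is a supermartingale. The second sum is at most $5$. So the branch brings more than $L\rho$ edges or slots with probability at most $\e^{5-L/18}$.

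We may assume that this fails for the first $L$ branches started in the ball. Until there are $L$ of them, new ones start at rate at most $2L^2\rho=2/p$. By comparison with a Poisson variable of mean $2$, fewer than $L/2$ start before time $p$, with overwhelming probability. Each branch ends with one leaf, and the claim follows by a union bound over the marks.
\end{proof}

\begin{lem}\label{lem:nearmin}
With overwhelming probability, at most $L^2$ marks lie within distance $4s$ of $x_0$ in $M$.
\end{lem}

\begin{proof}
Condition on a marked looptree that satisfies Lemma~\ref{lem:marks} and has diameter at most $\sigma/r$, which is allowed by Lemma~\ref{lem:osc}. By Lemma~\ref{lem:clt} it suffices to show that, for the Gaussian free field $G$, at most $L^2$ marks have a value within $h=5s$ of the minimum over all marks.

Split the marks greedily into $L$ classes, in each of which the mutual distances exceed $\rho$. For a mark $u$, consider the function $(1-\dL(u,\cdot)/\rho)^+$ on $\mathcal E$, extended by constants to the rest of the looptree. Its Dirichlet energy is at most $L^2/\rho$. The variance of $G_u$ given any nonempty set of other values in its class is an effective resistance, so it is at least $\rho/L^2=(L^2s)^2$.

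Reveal the values $G_1,G_2,\dots$ of one class in turn and put $m_j=\min_{i\le j}G_i$. Call $j$ a \emph{try} if $G_j\le m_{j-1}+h$, and a \emph{failure} if $|G_j-m_{j-1}|\le h$. By~\eqref{eq:hazard}, the first try after any stopping time is a failure with conditional probability at most $C/L+N\e^{-L^2}\le1/2$. Suppose that $L$ values lie within $h$ of the minimum of the class. After the first of them there are at least $L-1$ tries, and all are failures. This has probability at most $N2^{1-L}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cover}]
By~\eqref{eq:T}, a set of $L^{20}T(s^2)$ vertices contains more than $L^2$ marks with probability at least $1/2$. By Lemma~\ref{lem:marks}, with overwhelming probability no looptree ball of radius $2s^2$ is that large. By Lemma~\ref{lem:nearmin} the same holds for the ball of radius $4s$ around $x_0$ in $M$. If some ball of radius $2s$ in $M$ is that large, then given $M$ the vertex $x_0$ falls in it with probability at least $r^4$. So with overwhelming probability there is no such ball.

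Cut the contour into intervals having between $T(s^2/L^2)/4$ and $T(s^2/L^2)$ edges. There are at most $r^{-5}$ of them. By Lemma~\ref{lem:osc}, with overwhelming probability each has $\dL$-diameter at most $s^2$ and label oscillation at most $s/30$. By~\eqref{eq:cactus} their diameter in $\T_0$, and hence in $M$, is at most $s/10$.

Any $j$ edges of a looptree touch at least $j/2$ vertices. A ball of radius $s$ in $M$ contains an interval, so it has at least $T(s^2)/(8L^4)$ vertices. If a ball as in the second item meets $j$ intervals, then the ball with double radius contains them and has at least $jT(s^2)/(8L^4)$ vertices. Hence $j\le8L^{24}\le A$.
\end{proof}

We shall use the second item as follows. Take a path of $M$ inside a ball of radius $s$, and assign to each of its vertices one interval that visits it. Jump from the first vertex to the last vertex with the same interval, follow one edge, and repeat. This cuts the path into at most $2A$ \emph{pieces}, whose endpoints $a,b$ satisfy $d^\circ(a,b)\le s/10$. In particular
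\begin{equation}\label{eq:apriori}
d(u,v)\le s\quad\Longrightarrow\quad d^{2A}(u,v)\le As.
\end{equation}
The same argument along a geodesic of the looptree gives
\begin{equation}\label{eq:loop_map}
\dL(u,v)\le s^2\quad\Longrightarrow\quad d(u,v)\le As.
\end{equation}

\section{Two and three sources}\label{sec:sources}

\subsection{The bijection and the two estimates}

Take as sources either $x_1,x_2$ or $x_0,x_1,x_2$, and let $\kappa\in\{2,3\}$ be their number. A \emph{delay} is a family of integers $\tau_i$, up to a common shift, such that
\[|\tau_i-\tau_j|<d(x_i,x_j)\qquad\text{and}\qquad\tau_i-\tau_j\equiv d(x_i,x_j)\pmod2\qquad\text{for }i\ne j.\]
Put $g_i=f_i-\tau_i$ and $\ell=\min_ig_i$. Then $\ell$ varies by $\pm1$ along edges and its local minima are the sources.

By~\cite[Theorem~1]{BFG14}, which extends~\cite{Mie09}, maps with sources and a delay are in bijection with \emph{mobiles} with $\kappa$ faces. A mobile is a connected bipartite plane graph. Its white nodes are the vertices of $M$ other than the sources, labelled by $\ell$. It has a black node of degree $k_i$ inside the $i$'th face of $M$, around which the labels form a bridge. We still call the black nodes \emph{loops}. Each closed face $\F_i$ of the mobile contains one source $x_i$, and $M$ is recovered by applying the successor rule in each face. Consequently:
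\begin{enumerate}
\item[(P1)] Each edge of $M$ has its interior inside one face, and $\ell(v)=g_i(v)$ for every vertex $v\in\F_i$.
\item[(P2)] If an interval $I$ of the contour of a face links $u$ to $v$, then $d(u,v)\le\ell(u)+\ell(v)-2\min_I\ell+2$.
\end{enumerate}
The \emph{core} is obtained by repeatedly removing the nodes of degree one.

With two sources the core is a cycle. The delays are indexed by the \emph{levels} $0<t<d_{12}$, through $\tau_1=0$ and $\tau_2=d_{12}-2t$. By (P1), a white node $v$ of the cycle satisfies
\begin{equation}\label{eq:cycle}
\ell(v)=f_1(v)=t+\tfrac12\bigl(f_1(v)+f_2(v)-d_{12}\bigr)\ge t.
\end{equation}
Given $\zeta$ and $L$, we call $t$ \emph{wide} if the cycle has two white nodes with labels at most $t+\zeta$ that lie at distance more than $L^5\zeta$ in $M$.

\begin{prop}\label{prop:two}
Fix $\varepsilon\in(0,1/10]$ and let $\zeta=r\sqrt\sigma$ and $L=r^{-\varepsilon}$. The expected number of wide levels is at most $CL^{-1/2}\sqrt\sigma$.
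\end{prop}

With three sources the core is a theta graph, a figure eight, or a dumbbell. These have respectively two, one, and no nodes in $\F_0\cap\F_1\cap\F_2$. In a theta graph, three \emph{arms} link the two branch nodes. Arm $0$ separates $\F_1$ from $\F_2$, and for $j\in\{1,2\}$ arm $j$ separates $\F_0$ from $\F_j$. The \emph{ports} of a branch node are its three neighbours in the core if it is black, and the node itself if it is white. We call a delay \emph{$s$-tight} if the core is a theta graph and the three ports of one branch node have labels within $s$ of
\[\ell_*=(d_{12}-\tau_1-\tau_2)/2.\]

\begin{prop}\label{prop:three}
There is a universal constant $c_*\in(0,1)$ such that, for $s=r\sqrt\sigma$, the expected number of $s$-tight delays is at most $r^{1+c_*}\sigma$.
\end{prop}

\subsection{A counting formula}

We record with the core all the $k_i$ edges of each of its loops. If it has $h$ loops, with total length $\mu$, then it has $\mu$ white corners. We say that each is \emph{owned} by the loop that precedes it in the contour. A mobile is obtained by grafting on these corners a forest with $\mu$ roots, made of the other loops, and there are $\mu(n-1)!/(m+h)!$ such forests. A labelling is a choice of one bridge for each loop, subject to the \emph{closure} condition that the increments sum to zero along the cycles of the core.

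Count unrooted objects with the inverse of their number of automorphisms, and let $\Pi$ be the number of ways to choose all the bridges. There are $\Pi(n-1)!/(m+1)!$ pointed maps, and hence $\Pi(n-1)!/(m+2-\kappa)!$ maps with $\kappa$ distinct sources. For any property $\mathcal A$ of mobiles we get
\begin{equation}\label{eq:count}
\E\bigl[\#\{\text{delays with }\mathcal A\}\bigr]\le\sum_{\text{cores}}\frac{\mu}{m^{h+\kappa-2}}\;\P(\text{closure and }\mathcal A).
\end{equation}
On the right the forest is uniform and the bridges are independent and uniform.

A \emph{link} is a loop with an entry and a different exit. There are $m$ links up to rotation, so~\eqref{eq:count} is naturally expressed with independent uniform links. For $h$ such links, let $\Sigma_h$ be the total length and let $S_h$ be the sum of the label increments from entry to exit. Each length has the law of $\Delta$. The walk $S$ is symmetric, since the exit positions $a$ and $k-a$ are equally likely.

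\begin{lem}\label{lem:links}
\begin{enumerate}
\item Given the loops of the links, $\P(S_h=y)\le C/\sqrt{\Sigma_h}$ for every $y$.
\item The $h$ loops are distinct with probability at most $C\e^{-ch/H}$. Moreover $\E[\Sigma_h^2]\le2\sigma^2(h/H+h^2/H^2)$ and $\E[\e^{\Sigma_h/\sigma}]\le\e^{Ch/H}$.
\item Let $h_\rho=\lceil C_0\rho/w(\rho)\rceil$ with $C_0$ a large constant. For $\rho\ge1$ and $h\ge0$,
\[\P(S_{h_\rho}\le-3\sqrt\rho)\ge\frac14\qquad\text{and}\qquad\P\Bigl(\min_{j\le h}S_j\ge-2\sqrt\rho\Bigr)\le C\sqrt{\frac{h_\rho}{h+1}}.\]
\end{enumerate}
\end{lem}

\begin{proof}
Given also the exits, $S_h$ is log-concave, so its atoms are at most $C$ divided by its standard deviation~\cite{BMM22}. Its variance is $\sum_j\Delta_ju_j$, where $\Delta_j$ is the $j$'th length and $\E[u_j^{-1/2}\mid\Delta_j]\le C$. By convexity $(\sum_j\Delta_ju_j/\Sigma_h)^{-1/2}\le\sum_j\Delta_ju_j^{-1/2}/\Sigma_h$, which gives the first item.

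Put $p_i=(k_i-1)/m$, so $\sum_ip_i^2\ge1/(2H^2)$. A Poisson number of links, with mean $h$, has no repeated loop with probability
\[\prod_i(1+hp_i)\e^{-hp_i}\le\exp\bigl(-c\min(h/H,h^2/H^2)\bigr).\]
This number is at most $h$ with probability at least $1/2$, which gives the first bound of the second item. The other two follow from $\E[\Delta]=\sigma/H$ and $\Delta\le2\sigma$.

The sum $\sum_{j\le h_\rho}\min(\Delta_j,\rho)$ exceeds $C_0\rho/2$ with probability close to $1$. The first bound of the third item then follows from the first item and symmetry. For the second, add to the steps an arbitrarily small symmetric noise with a density. By Sparre Andersen's theorem the walk stays positive for $h$ steps with probability $\binom{2h}h4^{-h}\asymp(h+1)^{-1/2}$. By Harris's inequality, with probability at least $c/\sqrt{h_\rho}$ it stays positive up to time $h_\rho$ and then exceeds $5\sqrt\rho/2$. The Markov property at this time concludes the proof.
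\end{proof}

\subsection{Proof of the two-source estimate}

\begin{proof}[Proof of Proposition~\ref{prop:two}]
By~\eqref{eq:count} the expectation is at most
\[\sum_{h\ge1}\frac1h\,\E[\mu;\text{ distinct loops, closure, wide}],\]
for a cycle made of $h$ independent links, with $\mu=\Sigma_h$. Put $\rho=L^4\zeta^2$. We shall prove that, given distinct loops with $\mu\le\sigma/r$,
\begin{equation}\label{eq:two}
\P(\text{closure, wide})\le C\mu^{-1/2}\bigl(L^{-1/2}+L\rho/\mu\bigr).
\end{equation}
In all cases the left-hand side is at most $C\mu^{-1/2}$. So $\mu$ times this probability is at most
\[C\bigl(L^{-1/2}\mu^{1/2}+(L\rho)^{1/4}\mu^{1/4}+\mu\sqrt{r/\sigma}\bigr).\]
By Lemma~\ref{lem:links} and the Cauchy--Schwarz inequality, $\sum_hh^{-1}\E[\mu^q;\text{distinct}]\le C\sigma^q$ for $q\in\{1/4,1/2,1\}$. The proposition follows.

To prove~\eqref{eq:two}, note that the cycle contains either one loop of length at least $\mu/6$, or three disjoint runs of consecutive loops, each of total length at least $\mu/6$. In both cases one of these runs has neither of the two white nodes from the definition of a wide level in its interior. Fix such a run. Given everything else, closure has probability at most $C\mu^{-1/2}$ by Lemma~\ref{lem:links}. The other links form a chain with unconditioned labels. Call a white node of this chain \emph{low} if its label is within $\zeta$ of the minimum over the white nodes of the chain. We find an event, not involving the exits and bridges of the run and failing with probability $O(L^{-1/2}+L\rho/\mu)$, on which the low nodes are within distance $L^5\zeta$ of each other.

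\textsc{Step 1: low nodes are close along the chain.}
Condition on the exits, and place the white nodes on a line according to the variance of their label relative to the first one. First replace the labels by a Brownian motion on this line. Cut the line into cells of length $\rho$. Toss a fair coin for each cell, and keep a cell if it shows heads and the previous one shows tails. Two non-adjacent cells are both kept with probability $1/16$.

Let $G_i$ be the minimum over the nodes of a nonempty kept cell $i$, and let $b_i$ be the minimum over the other kept cells. Given the values in these other cells and the increments inside cell $i$, the variable $G_i$ is Gaussian with variance at least $\rho/2$. By~\eqref{eq:hazard},
\[\sum_i\P(b_i-5\zeta\le G_i\le b_i)\le\frac CL\sum_i\P(G_i\le b_i)+r^{-4}\e^{-L^2}\le\frac{C'}L.\]
So with probability $1-O(1/L)$, all nodes within $5\zeta$ of the minimum lie in two adjacent cells.

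We apply this to a subset of the nodes, of size bounded in terms of $r$, such that every node follows one of them by a distance at most $\delta\sigma$ on the line. If $\delta$ is small in terms of $r$, Doob's inequality for fourth moments shows that each label is within $\zeta$ of that of the preceding selected node, with probability $1-O(1/L)$. By Lemma~\ref{lem:clt}, with probability $1-O(1/L)$ the true low nodes are then within $3\rho$ of each other on the line. Crossing a link of length $k$ with exit $a$ adds at least $\frac23\min(a,k-a)$ to the variance. So the low nodes are within $\dL$-distance $5\rho$ of each other.

\textsc{Step 2: low nodes are close in the map.}
Cut the chain into successive minimal runs of total length at least $\rho$, which we call beads, and a remainder. There are at most $r^{-3}$ beads. Independently over the exits, each bead has $\dL$-length at least $\rho/8$ with probability at least $1/3$. With overwhelming probability, any $L$ consecutive beads thus have $\dL$-length more than $5\rho$.

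A bead is a run of total length less than $\rho$, followed by one loop. We go along the run on its left side and along the last loop on its shorter side. The low nodes are then linked by $O(L)$ intervals of the contours of $\F_1$ and $\F_2$, each containing at most $5\rho$ corners of the core. They are contained in intervals of this size from a list of $O(r^{-3})$ that does not depend on the labels. With overwhelming probability the labels of the core oscillate by at most $L\sqrt\rho$ on each interval of the list.

The forest is independent of the exits and labels of the core. By Lemma~\ref{lem:forest}, the $O(L\rho)$ trees grafted on the relevant intervals have depth $O(L^{3/2}\sqrt\rho)$, outside an event of probability $O(L^{-1/2}+L\rho/\mu)$. By (P2) the low nodes are then within distance $O(L^{5/2}\sqrt\rho)\le L^5\zeta$ of each other.
\end{proof}

\subsection{Proof of the three-source estimate}

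\begin{proof}[Proof of Proposition~\ref{prop:three}]
Let $p$ be the branch node in the definition of a tight delay and let $p'$ be the other one. Shift the labels so that the port of $p$ on arm $0$ has label $0$. Then $|\ell_*|\le s$, and the following conditions hold.
\begin{enumerate}
\item[(C1)] The other two ports of $p$ have labels in $[-2s,2s]$.
\item[(C2)] The white nodes of arm $0$ have labels at least $-2s$.
\item[(C3)] Let $u$ and $u'$ be white nodes of arms $1$ and $2$, and let $I$ be the interval of the contour of $\F_0$ that links them through $p$. Then $\min_I\ell\le\ell(u)+\ell(u')+2s$.
\end{enumerate}
Indeed $\ell=(g_1+g_2)/2\ge\ell_*$ on arm $0$. For (C3), we have $d_{12}\le f_1(u)+d(u,u')+f_2(u')$, which by (P1) and (P2) gives $2\ell_*\le2\ell(u)+2\ell(u')-2\min_I\ell+2$.

Give weight $1$ to a white branch node, and weight $\binom{k_i-1}2/m$ to the $i$'th loop with uniformly chosen ports. The total weight is $\sigma^2/(2m)$. By~\eqref{eq:count} it suffices to bound
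\begin{equation}\label{eq:three}
\frac1m\sum_{h_0,h_1,h_2\ge0}\ \sum_{p,p'}\mathrm{wt}(p)\,\mathrm{wt}(p')\;\E\bigl[\mu;\text{ distinct loops, closure, (C1)--(C3)}\bigr],
\end{equation}
where arm $j$ consists of $h_j$ independent links.

\textsc{Step 1: closure.}
Consider a loop of length $k$ with uniform ports. If they cut it into arcs $a_1,a_2,a_3$, the local limit theorem bounds the atoms of the pair of label differences between the ports by $C\sqrt{k/(a_1a_2a_3)}$. After averaging over the ports, this pair has atoms at most $C/k$. Similarly each coordinate has atoms at most $C/\sqrt k$.

Fix $h_j'\le h_j$ for $j\in\{1,2\}$, and let $\Sigma^{(j)}$ be the length of the last $h_j'$ links of arm $j$. Let $\Delta'$ be the length of $p'$, with $\Delta'=1$ if $p'$ is white. Condition on all the loops, and on the exits and bridges of all but $p'$ and these last links. Closure consists of two equations, and each can be handled either by an arm, with Lemma~\ref{lem:links}, or by $p'$. So its probability is at most
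\[C\,(\Delta'+\Sigma^{(1)})^{-1/2}(\Delta'+\Sigma^{(2)})^{-1/2}.\]
The weight of a black $p'$ is at most $\Delta'$ times the probability of drawing its loop as one more link. By exchangeability, $\E[\Phi\,\Delta'/(\Delta'+\Sigma^{(j)})]=\E[\Phi]/(h_j'+1)$ for every symmetric function $\Phi\ge0$ of the loops drawn. By the Cauchy--Schwarz inequality, closure and the sum over $p'$ together contribute a factor at most
\begin{equation}\label{eq:closure}
C\,(h_1'+1)^{-1/2}(h_2'+1)^{-1/2},
\end{equation}
even in the presence of such a $\Phi$. For a white $p'$ this bound is immediate.

Put $\Lambda=\log^2(1/r)$ and $h=h_0+h_1+h_2$. We first discard the terms with $h>\Lambda H$ or $\mu>\Lambda^2\sigma$. Bound the length of $p$ by $2\sigma$, and let $\Phi$ be the resulting bound for $\mu$, restricted to this event and to distinct loops. Lemma~\ref{lem:links} gives $\E[\Phi]\le C\sigma\e^{-c(\Lambda+h/H)}$. By~\eqref{eq:closure} with $h_j'=h_j$, these terms contribute at most $Cm^{-2}\sigma^3H^2\e^{-c\Lambda}=C\sigma\e^{-c\Lambda}$, which is negligible. From now on $h\le\Lambda H$, and we replace the factor $\mu$ by $\Lambda^2\sigma$.

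\textsc{Step 2: a first bound.}
Put $\omega=w(s^2)/w(\infty)$. For a loop of length $k$, condition (C1) has probability at most $C\min(1,s^2/k)$. So the total weight of $p$ under (C1) is at most $Cw(s^2)$. By Lemma~\ref{lem:links}, condition (C2) has probability at most $Cs/\sqrt{w(s^2)(h_0+1)}$. Together with~\eqref{eq:closure}, this bounds~\eqref{eq:three} by
\begin{equation}\label{eq:first}
C\,\frac{\Lambda^2\sigma}m\;s\sqrt{w(s^2)}\;(\Lambda H)^{3/2}\le C\Lambda^4r\sigma\sqrt\omega.
\end{equation}
This suffices if $\omega<r^{1/32}$. Assume from now on that $\omega\ge r^{1/32}$. We shall bound~\eqref{eq:three} by
\begin{equation}\label{eq:second}
C\Lambda^4r^{1+c}\sigma/\sqrt\omega,
\end{equation}
with $c$ universal. The geometric mean of~\eqref{eq:first} and~\eqref{eq:second} then proves the proposition.

If we ignore (C1), then the total weight of $p$ is at most $w(s^2)/\omega$, and the computation above gives~\eqref{eq:second} without the factor $r^c$. Such a factor is gained in each of the following cases.
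\begin{itemize}
\item If $\mu\le r^{1/4}\sigma$, from the factor $\mu$.
\item If $\min(h_1,h_2)\le r^{1/4}H$, from the sum of~\eqref{eq:closure}. Note that $H\ge\omega r^{-2}$.
\item If $p$ is longer than $r\sigma$, since the weight of such nodes under (C1) is at most $Cr\sigma^2/m$.
\end{itemize}
Exclude these cases. It remains to bound the conditional probability of (C3), given the labelled core, by a function of $p$ and of the first halves of arms $1$ and $2$ whose mean is at most $r^c$. Indeed, we can then treat (C2) as before and use the second halves for the closure.

\textsc{Step 3: regular scales.}
Call a power $\rho$ of $2$ \emph{regular} if $w(2^j\rho)\le2^{j/4}w(\rho)$ for all $j\ge0$. Put $g(\rho)=\sup_{j\ge0}w(2^j\rho)(2^j\rho)^{-1/4}$. We always have $g(\rho)\le2^{1/4}g(2\rho)$, and $g(\rho)=g(2\rho)$ unless $\rho$ is regular. Between the two ends of $[r^{3/4}\sigma,r^{1/2}\sigma]$, the function $g$ decreases by a factor at least $c\,\omega r^{-1/16}\ge cr^{-1/32}$. This interval thus contains at least $c\log(1/r)$ regular scales. Given a large constant $\Gamma$, we select among them $\rho_1<\dots<\rho_J$, with ratios at least $\Gamma$ and $J\ge c_\Gamma\log(1/r)$.

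Fix also a large integer $B$. Starting from $p$, we explore arms $1$ and $2$ in $J$ rounds. In round $i$ we read, on each arm, $B$ successive \emph{strings} of $h_{\rho_i}$ links. This uses $O(BJr^{1/2}H/\omega)$ links, so we stay in the first halves. By regularity, the length $\Sigma$ of a string at scale $\rho$ satisfies, for $y\ge1$,
\begin{equation}\label{eq:string}
\P(\Sigma>y\rho)\le h_\rho\,w(y\rho)/(y\rho)\le Cy^{-3/4}.
\end{equation}
Outside an event of probability $r^c$, the strings and $p$ therefore have total length at most $r^{3/8}\sigma\le r^{1/8}\mu$.

Given such a core, reveal in turn the trees grafted on the corners owned by $p$ and by each string. At each stage the remaining trees form a uniform forest, so Lemma~\ref{lem:forest} applies. Outside an event of conditional probability $O(BJr^{1/8})$, we can thus bound the depth of the trees of each string by $Y\sqrt\Sigma$. Here the variables $Y$ are independent of each other and of the core, with $\P(Y>y)=\min(1,Cy^{-1/2})$. The same holds for $p$.

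Define the \emph{amplitude} of a string, or of $p$, as $Y\sqrt\Sigma$ plus the oscillation of the labels on its loops. Given the loops, this oscillation has second moment at most $C\Sigma$. By~\eqref{eq:string} there is $q\in(0,1)$ such that the amplitude at scale $\rho$, divided by $\sqrt\rho$, has a bounded $q$'th moment. Call a string \emph{descending} if its label increment is at most $-\sqrt\rho$ and its amplitude is at most $C_1\sqrt\rho$. By Lemma~\ref{lem:links} we can fix $C_1\ge1$ so that this has probability at least $1/8$. We take $B\ge C_1+2$.

\textsc{Step 4: shortcuts.}
Let $Q_i\sqrt{\rho_i}$ be the sum of the amplitudes of $p$ and of all the strings before round $i$. Call round $i$ a \emph{success} if $Q_i\le1$ and its $2B$ strings are descending. In this case, let $u$ and $u'$ be the first endpoints of strings of this round, on arms $1$ and $2$, with label at most $-(B-1)\sqrt{\rho_i}$. All the labels on the contour of $\F_0$ between them are at least $-(B-1+C_1)\sqrt{\rho_i}$. Since $\sqrt{\rho_i}>2s$, this contradicts (C3).

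Let $\pi=8^{-2B}$. Given the previous rounds,
\[\E\bigl[1+Q_{i+1}^q;\text{ no success in round }i\bigr]\le1-\pi\mathbf 1_{\{Q_i\le1\}}+\Gamma^{-q/2}(Q_i^q+CB).\]
If $\Gamma$ is large enough, the right-hand side is at most $(1-\pi/2)(1+Q_i^q)$, whether $Q_i\le1$ or not. Also $\E[Q_1^q]\le C$, because $p$ has length at most $r\sigma\le\rho_1$. So there is no success with probability at most $C(1-\pi/2)^J\le r^c$. This proves~\eqref{eq:second}.
\end{proof}

\section{Approximation of a typical geodesic}\label{sec:surgery}

This section proves Theorem~\ref{thm:discrete}. We put
\[L=r^{-c_*/100},\qquad A=L^{1/20},\qquad R=r\sqrt\sigma,\qquad R_0=L^{-1/4}R,\qquad\zeta=L^{-6}R,\]
and we round $\zeta$ to an even integer. By Lemma~\ref{lem:osc}, Propositions~\ref{prop:cover}, \ref{prop:two}, and~\ref{prop:three}, and Markov's inequality, the following event has probability as close to $1$ as we wish.
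\begin{enumerate}
\item[(E1)] We have $d_{12}\le A\sqrt\sigma$.
\item[(E2)] The second item of Proposition~\ref{prop:cover} holds for $s\in\{R_0,R,2LR\}$ and for each of $\T_0,\T_1,\T_2$.
\item[(E3)] At most $L^{-2/5}\sqrt\sigma$ levels are wide.
\item[(E4)] At most $L^3r^{1+c_*}\sigma$ delays are $2LR$-tight.
\end{enumerate}
We work on this event, and the rest of the argument is deterministic.

\subsection{Thin and thick pieces}

Let $\gamma$ be a geodesic from $x_1$ to $x_2$. Cut it into \emph{blocks} of length $R$, the last one being possibly shorter. A block is \emph{inner} if it is not among the first three or the last three. As explained before~\eqref{eq:apriori}, cut each block into at most $2A$ pieces $[a,b]$ with $d^\circ(a,b)\le R$. For each piece there are branches $\gamma_a$ and $\gamma_b$ of $\T_0$, from $a$ and $b$ to a common vertex $o$, with total length at most $R$.

Put $\phi_1=f_1-f_0$ and $\phi_2=f_2-f_0$. They change by $0$ or $\pm2$ along edges. Both are nondecreasing along $\gamma_a$ and $\gamma_b$. Along $\gamma$, the function $\phi_1$ is nondecreasing, $\phi_2$ is nonincreasing, and $\phi_1-\phi_2$ increases by $2$ at each step. In particular $\phi_1(o)\ge\phi_1(b)$ and $\phi_2(o)\ge\phi_2(a)$. We may thus define
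\begin{align*}
a'&=\text{the first vertex of }\gamma_a\text{ with }\phi_1(a')\ge\phi_1(b)-\zeta,\\
b'&=\text{the first vertex of }\gamma_b\text{ with }\phi_2(b')\ge\phi_2(a)-\zeta.
\end{align*}
The piece is \emph{thin} if $\phi_2(a')\le\phi_2(a)+\zeta$ and $\phi_1(b')\le\phi_1(b)+\zeta$, and \emph{thick} otherwise.

\begin{lem}\label{lem:thin}
If $[a,b]$ is a thin piece of an inner block with fewer than $R_0/20$ wide levels, then $d^{2A+2}(a,b)\le d(a,b)+2AR_0$.
\end{lem}

\begin{proof}
Put $j=d(a,a')$ and $j'=d(b,b')$. Since $f_0(a')=f_0(a)-j$, thinness gives $f_2(a')\le f_2(a)-j+\zeta$. Also $f_1(a')\le f_1(a)+j$. Therefore
\[f_1(a')+f_2(a')\le d_{12}+\zeta\qquad\text{and}\qquad f_1(a)+j-\zeta\le f_1(a')\le f_1(a)+j.\]
As $\phi_1(a')\in[\phi_1(b)-\zeta,\phi_1(b)]$, we infer that $|2j-\phi_1(b)+\phi_1(a)|\le\zeta$. Symmetrically we have $f_1(b')+f_2(b')\le d_{12}+\zeta$, then $0\le f_1(b')-f_1(b)+j'\le\zeta$, and $|2j'-\phi_2(a)+\phi_2(b)|\le\zeta$. Summing, we get
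\[|j+j'-d(a,b)|\le\zeta\qquad\text{and}\qquad|f_1(a')-f_1(b')|\le3\zeta.\]

The value $f_1(a')$ is within $2\zeta$ of the levels of the block. So there is a level $t$ that is not wide, with $|t-f_1(a')|\le R_0/10$. Each of $a'$ and $b'$ lies on a path from $x_1$ to $x_2$ of length at most $d_{12}+\zeta$. By (P1) these paths meet the cycle of level $t$ at white nodes, whose labels lie in $[t,t+\zeta]$ by~\eqref{eq:cycle}. These two nodes are within distance $L^5\zeta$ of each other. Hence
\[d(a',b')\le R_0/5+O(\zeta)+L^5\zeta\le R_0.\]
We go from $a$ to $a'$ along $\gamma_a$, then to $b'$ using~\eqref{eq:apriori}, and then to $b$ along $\gamma_b$. The total cost is at most $j+j'+AR_0$.
\end{proof}

\subsection{Thick pieces are rare}

\begin{lem}\label{lem:thick}
At most $CL^{15}r^{c_*-1}+CA^2/(Lr)$ inner blocks contain a thick piece.
\end{lem}

\begin{proof}
Choose one thick piece $[a,b]$ in each such block. Exchanging the roles of $x_1$ and $x_2$ if necessary, assume that $\phi_2(a')>\phi_2(a)+\zeta$. Then $a'\ne a$, so $\phi_1(a')=\phi_1(b)-\zeta$.

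\textsc{Step 1: a square of delays.}
Take $\tau_0=0$ and
\[\phi_1(b)-\zeta<\tau_1<\phi_1(b),\qquad\phi_2(a)<\tau_2<\phi_2(a)+\zeta,\]
where $\tau_i$ has the parity of $\phi_i$. Each $\tau_i$ lies strictly between two values of $\phi_i$, so $|\tau_i|<d(x_0,x_i)$. Moreover
\begin{equation}\label{eq:locate}
|\tau_1-\tau_2-(f_1-f_2)(a)|\le3R,
\end{equation}
and the block is inner, so $|\tau_1-\tau_2|<d_{12}$. We thus have $(\zeta/2-1)^2$ delays. Fix one of them.

Let $\C$ be the closed curve made of the following three paths. The path $P_0$ goes from $a'$ back to $a$ along $\gamma_a$, and then to $b$ along $\gamma$. The path $P_1$ goes from $b$ to $o$ along $\gamma_b$. The path $P_2$ goes from $o$ back to $a'$ along $\gamma_a$. Recall that $g_i-g_0=\phi_i-\tau_i$. By monotonicity, $g_1<g_0$ on the first part of $P_0$ and $g_2<g_0$ on its second part. Also $g_0<g_1$ on $P_1$ and $g_0<g_2$ on $P_2$. By (P1),
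\[P_i\cap\F_i=\varnothing\qquad\text{for }i=0,1,2.\]

\textsc{Step 2: a triple point.}
We use the classical argument behind Sperner's lemma. Let $\mathcal N=\F_0\cap\F_1\cap\F_2$, a finite set of nodes disjoint from $\C$. For a point of the sphere outside $\mathcal N$, consider its three spherical distances to the faces, normalised to have sum $1$. This defines a continuous map to the boundary of a triangle. The $i$'th coordinate is positive on $P_i$, so the image of $\C$ has winding number $\pm1$. Thus $\C$ is not contractible in the complement of $\mathcal N$.

If $\mathcal N$ were contained in one component of the complement of $\C$, it would be contained in an arc disjoint from $\C$. This is impossible, because the complement of an arc is simply connected. So $\mathcal N$ meets two components. The core is therefore a theta graph, and $\C$ separates its branch nodes. One of these two components contains at most one source, and we let $p$ be its branch node.

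A port $v$ of $p$ lies in this component or on $\C$, and it belongs to two faces of the mobile. So there is an index $i$ such that $\ell(v)=g_i(v)$ and every path from $v$ to $x_i$ meets $\C$. Now $\C$ stays within distance $2R$ of $a$, and $g_0,g_1,g_2$ all equal $\ell_*+O(R)$ on $\C$. Therefore $\ell(v)=g_i(v)=\ell_*+d(v,a)+O(R)$. Since $\ell(v)\le g_j(v)\le g_j(a)+d(v,a)$, we get
\begin{equation}\label{eq:tripod}
g_j(v)=\ell_*+d(v,a)+O(R)\qquad\text{for }j=0,1,2.
\end{equation}

\textsc{Step 3: counting the blocks.}
Suppose first that, for every delay of the square, the three ports of $p$ lie within distance $LR$ of $a$. By~\eqref{eq:tripod} all these delays are $2LR$-tight. By~\eqref{eq:locate} a given delay arises from $O(1)$ blocks. By (E4) the number of such blocks is at most $CL^3r^{1+c_*}\sigma/\zeta^2\le CL^{15}r^{c_*-1}$.

For each remaining block, choose a delay and a port $v$ with $d(v,a)>LR$, and take $i$ as in Step~2. Follow a branch of $\T_i$ from $v$ until it meets $\C$, at a vertex $z$. Let $q$ be the node of this branch that comes $LR/2$ steps before $z$. Every vertex $y$ of the branch between $v$ and $z$ satisfies
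\[g_j(v)-d(v,y)\le g_j(y)\le g_j(z)+d(y,z).\]
By~\eqref{eq:tripod} both bounds equal $\ell_*+d(y,z)+O(R)$, for every $j$. Hence
\begin{equation}\label{eq:branch}
(f_1-f_2)(y)=(f_1-f_2)(a)+O(R).
\end{equation}

Consider such blocks among $L$ consecutive ones. Their nodes $q$ lie in a ball of radius $2LR$. By (E2) these nodes fall into at most $3A$ classes, each having diameter at most $LR/5$ in one of the three trees. Two branches from the same class merge within $LR/5$ steps, before reaching their vertices $z$. By~\eqref{eq:branch} the two blocks are then within distance $O(R)$ of each other. So there are $O(A)$ such blocks among $L$ consecutive ones, and $O(A^2/(Lr))$ in total by (E1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:discrete}]
Call a block exceptional if it is not inner, or has at least $R_0/20$ wide levels, or contains a thick piece. By (E3) and Lemma~\ref{lem:thick} there are $O(L^{-3/20}/r)$ exceptional blocks. We cross each of their pieces in one step, at cost at most $R$. The total cost of these steps is $O(AL^{-3/20}\sqrt\sigma)$.

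There are $O(A^2/r)$ other pieces, to which we apply Lemma~\ref{lem:thin}. The total error for them is $O(A^3L^{-1/4}\sqrt\sigma)$. So for some $K=O(A^3/r)$,
\[d^K(x_1,x_2)\le d_{12}+CL^{-1/10}\sqrt\sigma.\]
It remains to take $r$ small enough in terms of $\delta$.
\end{proof}

\section{Identification of the limit}\label{sec:limit}

\begin{proof}[Proof of Theorem~\ref{thm:degrees}]
Point $M^n$ at $x_0$ and view $(2\sigma_n)^{-1/2}d$ as a function of two rescaled contour times. By~\eqref{eq:cactus} and~\eqref{eq:Marzouk} these functions are tight, as in~\cite{LG07}. Take a subsequence along which they converge to a continuous pseudo-distance $D$, jointly with~\eqref{eq:Marzouk}.

The leaves are the negative steps of $W^n$, whose increments are exchangeable up to a cyclic shift, and their number diverges. They are thus asymptotically uniformly spread along the contour. Consequently the maps converge along the subsequence to $[0,1]/\{D=0\}$ in the Gromov--Hausdorff--Prokhorov topology. Also the times of last visit of $x_1$ and $x_2$ converge to independent uniform times $V_1,V_2$, independent of the rest. By Skorokhod's representation theorem we assume that all these convergences are almost sure. It suffices to show that $D=D^*$.

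By~\eqref{eq:cactus} we have $D\le D^\circ$. Applying~\eqref{eq:loop_map} with $\eta=1/2$ and letting $r\to0$ shows that $D$ vanishes on $\{d_{\mathscr L}=0\}$. The triangle inequality gives $D\le D^*$.

Fix $\delta>0$ and let $K$ be given by Theorem~\ref{thm:discrete}. With probability at least $1-\delta$, the event in that theorem holds for infinitely many $n$. For such $n$, an optimal chain is described by $K$ pairs of corners, in which consecutive pairs share a vertex. If $x_0$ occurs in the chain, we replace it by a corner with minimal label, at a cost $O(K)$. Extract a subsequence along which the $2K$ rescaled times converge. Corners at the same vertex give times at $d_{\mathscr L}$-distance $0$, so the limit is a chain as in~\eqref{eq:Dstar}. By~\eqref{eq:cactus},
\[D^*(V_1,V_2)\le D(V_1,V_2)+\delta.\]
Letting $\delta\to0$, we get $D^*=D$ Lebesgue almost everywhere on $[0,1]^2$. Both functions are continuous, since $D^*$ is a pseudo-distance bounded by $D^\circ$. So they are equal.
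\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Levy}]
A uniform cyclic shift of $W^n$ has exchangeable increments, and after rescaling it converges to the L\'evy bridge. The sum of its squared increments is $\sigma_n^2+1$. By~\cite[Theorem~16.23]{Kal02}, the ratio $\sigma_n/a_n$ and the ratios $k_{n,i}/\sigma_n$ converge jointly in distribution to some random $\varsigma\in(0,\infty)$ and $\bth$. Given these, $X^{\mathrm{ex}}$ has the law of $\varsigma X^{\bth}$. Assume that this convergence is almost sure, and apply Theorem~\ref{thm:degrees} conditionally on the degrees. Multiplying $X$ by $\varsigma$ multiplies $Z$ and $D^*$ by $\sqrt\varsigma$, which gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:volume}]
Given $\bth$, choose degrees that satisfy~\eqref{eq:hyp}. Then $m/T(r^2\sigma_n)\to\psi_{\bth}(r^{-2})$. By Proposition~\ref{prop:cover} and Theorem~\ref{thm:degrees}, for $r$ small and with probability at least $1-r$, all $x\in\Map(X^{\bth})$ satisfy
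\[\Vol(B(x,r/2))\le r^{-\eta}/\psi_{\bth}(r^{-2})\qquad\text{and}\qquad\Vol(B(x,r))\ge r^{\eta}/\psi_{\bth}(r^{-2}).\]
We conclude by the Borel--Cantelli lemma along powers of $2$, using $\psi_{\bth}(2\lambda)\le4\psi_{\bth}(\lambda)$.

In the L\'evy case we condition on $\varsigma$ and $\bth$. It remains to show that $\psi_{\bth}(\lambda)=\lambda^{o(1)}\psi(\lambda)$ almost surely as $\lambda\to\infty$. If there is a Gaussian component, both functions are of order $\lambda^2$. Otherwise, consider the sum of $\min(\lambda y,\lambda^2y^2)$ over the jumps $y\le1$ of the unconditioned process on $[0,1/2]$. Its mean is of order $\psi(\lambda)$, because the paths have infinite variation, and its variance is $O(\lambda^2)$. By Chebyshev's inequality, it is almost surely within $\lambda^{1+\eta}$ of its mean for all large powers $\lambda$ of $2$. This transfers to each half of the bridge by absolute continuity and time reversal. The claim follows, since both $\psi$ and $\psi_{\bth}$ are at least $c\lambda$ for large $\lambda$.

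The lower bound on volumes bounds the Minkowski dimensions from above, by a packing argument. The upper bound on volumes bounds the Hausdorff and packing dimensions from below, by the mass distribution principles.
\end{proof}

\end{document}
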